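\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\bdd}{\partial}
\newcommand{\Aaa}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}

\begin{document}

\title[When one stabilization is enough]{Multiple Heegaard splittings: one stabilization suffices in genus $2$, and in no higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any two genus $2$ Heegaard splittings of a closed orientable $3$-manifold become isotopic after one stabilization. This settles the case left open by Berge and Scharlemann. No higher genus has this property: for every $g\geq 3$ there is a closed hyperbolic $3$-manifold with two genus $g$ splittings, each of Hempel distance $3$, that require two stabilizations.
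\end{abstract}

\maketitle

\section{Introduction}

In 1999 Rubinstein and Scharlemann \cite{RS} published a catalogue of the ways in which two genus $2$ Heegaard splittings of a closed orientable $3$-manifold can be related. They concluded from it that one stabilization always makes two such splittings isotopic. Berge later found that a family had been left out. The catalogue was completed in \cite{BS} (see also \cite{Sc}) by the addition of the \emph{Dehn-derived} pairs, which fall into three classes $M_H$, $M_{hybrid}$ and $M_{\times I}$. Berge and Scharlemann recovered the stabilization theorem for the first two classes. For $M_{\times I}$ they proved that two stabilizations are enough, and left open whether one is.

This is the genus $2$ case of the Stabilization Conjecture \cite[Problem 3.89]{Ki}. As in \cite{RS}, we call two splittings isotopic if their splitting \emph{surfaces} are isotopic. If isotopies must also respect an ordering of the handlebodies, the conjecture fails in every genus $g\ge2$, by work of Hass, Thompson and Thurston \cite{HTT}; their examples consist of a single surface with its two orderings. Counterexamples for unordered splittings are due to Bachman \cite{Ba}, Johnson \cite{Jo2} and Takao \cite{Ta}. These are amalgamations or connected sums, and so are weakly reducible. In high genus they require many stabilizations, but the lowest genus they reach is $4$, in a reducible manifold \cite{Ta}. To our knowledge genus $2$ and genus $3$ have both remained open.

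We decide the question in every genus:
\begin{itemize}
\item Any two genus $2$ Heegaard splittings of a closed orientable $3$-manifold become isotopic after one stabilization (Theorem \ref{thm:two}).
\item For every $g\geq3$ there is a closed orientable hyperbolic $3$-manifold with a Dehn-derived pair of genus $g$ splittings, each of Hempel distance $3$, that become isotopic after two stabilizations but not after one (Theorem \ref{thm:high}).
\end{itemize}
Splittings of genus at most $1$ are unique \cite{BO}, so one stabilization suffices for all pairs of genus $g$ splittings if and only if $g\leq 2$.

The isotopy that we find for $M_{\times I}$ exchanges the two sides of the original construction, whereas the isotopies in \cite{BS} preserve them. Theorem \ref{thm:sides} shows that the exchange cannot be avoided: among side-preserving isotopies, the bound of two stabilizations in \cite{BS} is sharp.

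\bigskip

The paper is arranged as follows. Section \ref{sect:two} proves the genus $2$ theorem. Section \ref{sect:examples} constructs the examples, and Section \ref{sect:distance} arranges that they have large distance in a certain subsurface $\Sigma$. Section \ref{sect:pages} shows that a generic surface of genus $g+1$ misses a copy of $\Sigma$. From two such copies, one on each side of a Heegaard surface, we define an algebraic invariant in Section \ref{sect:type}. Section \ref{sect:change} shows that the choice of copies does not matter, and Section \ref{sect:end} completes the proofs.

Several of the tools are borrowed. The scheme of following a spanning position through an isotopy of sweep-outs is Johnson's \cite{Jo1,Jo2}. Proposition \ref{prop:page} is a version, for two-parameter families, of the subsurface argument of Johnson, Minsky and Moriah \cite{JMM}. The determinant in Section \ref{sect:type} is a simple case of the Fox calculus invariants of Lustig and Moriah \cite{LM}, and what it detects is essentially Engmann's phenomenon for sums of lens spaces \cite{En}.

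\section{One stabilization in genus $2$}\label{sect:two}

The construction of \cite[Section 2]{BS} makes sense in any genus. Let $M_0=H_a\cup_S H_b$ be a genus $g$ Heegaard splitting. Let $\lambda_0,\lambda_1\subset S$ be disjoint curves, each \emph{primitive} in both handlebodies, that is, crossed exactly once by some meridian disk. Let $M$ be obtained by Dehn surgery on both curves. Write $W_i$ for the solid torus glued in at $\lambda_i$, and $\Sigma$ for the complement in $S$ of annular neighborhoods of $\lambda_0$ and $\lambda_1$. Then
\[ M=H_a\cup H_b\cup W_0\cup W_1,\qquad H_a\cap H_b=\Sigma, \]
and $W_i$ meets $H_a$ and $H_b$ in annuli $\Aaa_{ia}$ and $\Aaa_{ib}$, whose cores we still call $\lambda_i$. By primitivity there are two genus $g$ Heegaard splittings
\[ M=(H_a\cup W_i)\cup_{P_i}(H_b\cup W_{1-i}),\qquad i=0,1. \]

\begin{defin}
The splittings $P_0,P_1$ form a \emph{Dehn-derived pair}. The pair is of class $M_{\times I}$ if there are once-punctured tori $A,B$ and product structures $H_a=A\times I$, $H_b=B\times I$ so that, in $M_0$, each $\lambda_i$ lies in the interiors of both $A\times\{i\}$ and $B\times\{i\}$.
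\end{defin}

We recognize stabilizations as in \cite{BS}.

\begin{lemma}\label{lem:handle}
Let $X\cup Y$ and $X'\cup Y'$ be Heegaard splittings of $M$, with $X$ obtained from $X'$ by adding one $1$-handle. Then $X\cup Y$ is a stabilization of $X'\cup Y'$.
\end{lemma}

\begin{proof}
A pushed-in copy of $\bdd X$ is a Heegaard surface for the handlebody $Y'$. Every Heegaard splitting of a handlebody is obtained by stabilizing the trivial one \cite{ST}.
\end{proof}

The next fact is from \cite[Section 4]{BS}. We include a proof to show that the genus plays no role.

\begin{prop}\label{prop:upper}
The splittings in a Dehn-derived pair become isotopic after two stabilizations.
\end{prop}

\begin{proof}
Let $N_a=H_a\cup W_0\cup W_1$, and let $\sigma_i$ be a spanning arc of $\Aaa_{ia}$. Drilling $\sigma_{1-i}$ out of $N_a$ leaves the boundary connected sum of $H_a\cup W_i$ and $W_{1-i}$. Its complement is $H_b$ with a $1$-handle added, so by Lemma \ref{lem:handle} this is a stabilization of $P_i$. Drilling out $\sigma_i$ as well leaves the boundary connected sum of $H_a$, $W_0$ and $W_1$, and adds another $1$-handle to the complement. This is a second stabilization, and it does not depend on $i$.
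\end{proof}

Here is what was previously known in genus $2$.

\begin{thm}[Rubinstein--Scharlemann, Berge--Scharlemann]\label{thm:known}
Two genus $2$ Heegaard splittings of a closed orientable $3$-manifold either become isotopic after one stabilization or, up to isotopy, form a Dehn-derived pair of class $M_{\times I}$.
\end{thm}

Indeed, one stabilization suffices for the pairs accounted for in \cite{RS}, and any other pair is Dehn-derived \cite[Proposition 5.1]{BS}. Every such pair is of class $M_H$, $M_{hybrid}$ or $M_{\times I}$, by \cite[Section 6]{BS} and \cite{Be}. The first two classes are treated in \cite[Proposition 3.1 and Section 4]{BS}.

\begin{prop}\label{prop:product}
The splittings in a Dehn-derived pair of class $M_{\times I}$ have a common stabilization of genus $3$.
\end{prop}

\begin{proof}
Work first in $M_0$. Let $\Aaa\subset S$ be a thin annulus parallel to $\lambda_0$, close to it but disjoint from it. The closure $T$ of $S-\Aaa$ is a twice-punctured torus. It contains $\lambda_0$, $A\times\{1\}$ and $B\times\{1\}$, and $\lambda_0$ is parallel to a component of $\bdd T$. Let $U_0$ be a regular neighborhood of $T$ in $M_0$. Its complement is obtained by gluing $H_a$ to $H_b$ along $\Aaa$. Since $\lambda_0$ is primitive, this complement is a genus $3$ handlebody. Both surgery curves lie in the interior of $U_0$. Let $U\subset M$ be the result of doing the surgeries in $U_0$.

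The complement of $A\times\{1\}$ in $T$ is a pair of pants. So $T$ is a regular neighborhood in $S$ of the union of $A\times\{1\}$, $\lambda_0$ and an arc joining them. It follows that $U_0$ is the boundary connected sum of a neighborhood of $A\times\{1\}$ and a neighborhood of $\lambda_0$. The first summand is obtained from $H_a=A\times I$ by shrinking it away from $\lambda_0$ and thickening it across $\lambda_1$. After surgery it is therefore isotopic to the handlebody $H_a\cup W_1$ of $P_1$. The second summand becomes the solid torus $W_0$. Hence $U$ is obtained from $H_a\cup W_1$ by adding a $1$-handle. So $\bdd U$ is a genus $3$ Heegaard surface, and by Lemma \ref{lem:handle} it is a stabilization of $P_1$.

The definition of $U$ is symmetric in $A$ and $B$. The same argument, applied to $B\times\{1\}\subset T$, shows that $U$ is obtained from $H_b\cup W_1$ by adding a $1$-handle. But $H_b\cup W_1$ is a handlebody of $P_0$. So $\bdd U$ is also a stabilization of $P_0$.
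\end{proof}

Theorem \ref{thm:known} and Proposition \ref{prop:product} together give:

\begin{thm}\label{thm:two}
Any two genus $2$ Heegaard splittings of a closed orientable $3$-manifold become isotopic after a single stabilization.
\end{thm}

\section{A set of examples in every genus}\label{sect:examples}

Fix $g\geq2$. Let $A$ be the flat torus $\R^2/\Z^2$ with a small open disk about the origin removed. It contains straight simple closed curves in the classes $(2,3)$ and $(3,-2)$. Choose a homomorphism $\Z^2\to\Z/(g-1)$ that sends both classes to generators. One exists by the Chinese remainder theorem, because a plane over a finite field is not the union of two lines. The associated cyclic cover $F$ of $A$ is a torus with $g-1$ holes. The preimages $\alpha_0,\alpha_1\subset F$ of the two curves are connected and non-separating.

Let $H$ be the genus $g$ handlebody $F\times I$, and put $\lambda_i=\alpha_i\times\{i\}$. An arc in $F$ that crosses $\alpha_i$ once gives a meridian disk of $H$, so $\lambda_i$ is primitive. Let $\F=\Z/13$. The class of $\alpha_i$ is the transfer of the class of its image, and $(3,-2)\equiv 8\,(2,3)\pmod{13}$. Thus
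\begin{equation}\label{eq:hom}
\lambda_0,\lambda_1\text{ are independent in }H_1(H;\Z),\quad\text{but}\quad\lambda_1=8\lambda_0\text{ in }H_1(H;\F).
\end{equation}
In particular $\Sigma$ is connected. It has four boundary components, and $\chi(\Sigma)=2-2g$.

Let $H_a,H_b$ be copies of $H$. Form $M_0$ by gluing them with a homeomorphism $\theta$ of $\bdd H$ that is the identity outside $\Sigma$; we choose $\theta$ in Section \ref{sect:distance}. Form $M$ by surgery on each $\lambda_i$, along a slope that meets the framing given by $S$ twice. Then $\lambda_i=w_i^2$ for a generator $w_i$ of $\pi_1W_i$. We obtain a Dehn-derived pair $P_0,P_1$, which is of class $M_{\times I}$ when $g=2$.

\begin{lemma}\label{lem:four}
Every meridian of $H$ meets $\lambda_0\cup\lambda_1$ at least four times.
\end{lemma}

\begin{proof}
The lifts of the horizontal and vertical arcs in $A$ cut $F$ into squares with truncated corners. In each square, $\alpha_0$ has two arcs around each of two opposite corners, and $\alpha_1$ has two arcs around each of the other two corners. The products of the cutting arcs with $I$ form a family $\mathcal E$ of disks that cuts $H$ into balls. Each ball has four copies of disks of $\mathcal E$ in its boundary; call them scars. The scars are arranged in a cycle, with neighbors joined by two arcs of $\lambda_0\cup\lambda_1$. No arc joins a scar to itself, so $\bdd\mathcal E$ and $\lambda_0\cup\lambda_1$ are in minimal position.

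Let $D$ be a meridian disk. Put $\bdd D$ in minimal position with both families of curves, and remove any circles of $D\cap\mathcal E$. If $D$ misses $\mathcal E$, then $\bdd D$ divides the scars of one ball into two non-empty sets, and so crosses at least four arcs. Otherwise two outermost subdisks of $D$ give two disjoint subarcs of $\bdd D$. Each runs from a scar back to that scar and separates the other three scars, so each crosses at least two arcs.
\end{proof}

\begin{lemma}\label{lem:three}
Every meridian of $H\cup W_i$ meets $\lambda_{1-i}$ at least three times.
\end{lemma}

\begin{proof}
Let $\Aaa=H\cap W_i$, an incompressible annulus, and let $D$ be a meridian disk. Put $\bdd D$ in minimal position with $\bdd\Aaa$ and $\lambda_{1-i}$, and remove any circles of $D\cap\Aaa$. If $D$ misses $\Aaa$, let $D'=D$. Otherwise let $D'$ be an outermost subdisk cut off by $\Aaa$. The disk $D'$ cannot lie in $W_i$, since there its boundary would either be parallel to $\lambda_i$ or cross $\lambda_i$ exactly once. So $D'\subset H$, and $D'$ is essential by minimality. It can be isotoped to meet $\lambda_i$ at most once, without changing its intersection with $\lambda_{1-i}$. Now apply Lemma \ref{lem:four}.
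\end{proof}

\section{Distance}\label{sect:distance}

Identify each $P_i$ with $S$ by a homeomorphism that is the identity on $\Sigma$. An essential curve $\gamma\subset S$ \emph{cuts} $\Sigma$ if it is isotopic to neither $\lambda_0$ nor $\lambda_1$. Its \emph{projection} is then the set of components of $\gamma\cap\Sigma$, taken in minimal position and regarded as vertices of the arc and curve graph of $\Sigma$. Every meridian of $H\cup W_i$ cuts $\Sigma$. Distance in this graph is bounded in terms of intersection number. So there is a constant $\kappa$ such that, if two curves cut $\Sigma$ and meet at most $12$ times, the union of their projections has diameter at most $\kappa$.

The following is an easy case of results of Li \cite{Li} and Masur--Schleimer \cite{MS}.

\begin{lemma}\label{lem:bounded}
The projections of the meridians of $H\cup W_i$ form a bounded set.
\end{lemma}

\begin{proof}
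Write $\lambda=\lambda_0\cup\lambda_1$. Let $E$ be a meridian disk that meets $\lambda$ in the least possible number $m$ of points; by Lemma \ref{lem:three}, $m\geq3$. Let $D$ be any meridian disk. Put $\bdd D$, $\bdd E$ and $\lambda$ in pairwise minimal position, and remove circles of $D\cap E$. It is enough to find a component of $\bdd D\cap\Sigma$ that misses $E$, so assume $D\cap E\neq\emptyset$. Let $\omega\subset\bdd D$ be the arc cut off by an outermost subdisk of $D$. Surgery on $E$ along this subdisk gives two meridian disks, so $m+2|\omega\cap\lambda|\geq2m$. Thus $\omega$ crosses $\lambda$ at least twice, and contains the required component.
\end{proof}

Let $d_\Sigma(P_i)$ be the distance between the projections of the meridian sets of the two sides of $P_i$. A pseudo-Anosov map of $\Sigma$ has unbounded orbits in the arc and curve graph \cite{MM}. By Lemma \ref{lem:bounded}, we may therefore take $\theta|\Sigma$ to be a power of such a map, so high that
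\begin{equation}\label{eq:far}
d_\Sigma(P_i)>(3g+7)\kappa\qquad\text{for }i=0,1.
\end{equation}
This fixes $M$ for the rest of the paper.

\begin{prop}\label{prop:hyp}
Both $P_0$ and $P_1$ have Hempel distance $3$, and $M$ is hyperbolic.
\end{prop}

\begin{proof}
As in \cite[Section 7]{BS}, $H_a\cup W_i$ has a meridian that misses $\lambda_i$, and $H_b\cup W_{1-i}$ has one that misses $\lambda_{1-i}$. So the distance is at most $3$. Suppose an essential curve $\gamma$ misses a meridian of each side. By Lemma \ref{lem:three}, $\gamma$ is neither $\lambda_0$ nor $\lambda_1$. Then $d_\Sigma(P_i)\leq2\kappa$, contrary to \eqref{eq:far}. A closed orientable manifold with a splitting of distance $3$ is irreducible, atoroidal and not Seifert fibered \cite{He}, so it is hyperbolic by geometrization.
\end{proof}

\section{Pages}\label{sect:pages}

Choose spines for the handlebodies $V_-=H_a\cup W_0$ and $V_+=H_b\cup W_1$ of $P_0$. Identify the complement of the spines with $S\times\R$, with $V_-$ below $V_+$, and write $S_s=S\times\{s\}$. For any compact interval $J$, the closure of $M-(\Sigma\times J)$ consists of copies of $H_a,W_0,H_b,W_1$ glued in a cycle along four annuli. We keep the same names for these copies.

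\begin{defin}
A \emph{page} is a surface $h(\Sigma)\times\{s\}$, where $h$ is a diffeomorphism of $S$ isotopic to the identity. We regard $h$ as part of the data, and call the page \emph{straight} if $h$ is the identity.

A closed surface $Q\subset M$ is \emph{tame} if it contains neither spine, every critical point of the height function on $Q\cap(S\times\R)$ has the local form $\pm x^2\pm y^k$ with $k\in\{2,3,4\}$, and no level contains more than three critical points.
\end{defin}

After a small perturbation, every surface in a given two-parameter family is tame. This follows from multijet transversality (see \cite{Ce}). Indeed a worse critical point, four critical points on one level, and passage through three chosen points of a spine are all conditions of codimension at least $3$.

\begin{prop}\label{prop:page}
Every tame surface $Q$ of genus $g+1$ is disjoint from some page.
\end{prop}

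\begin{proof}
Suppose not. Choose regular values $s_-\ll0\ll s_+$. The critical values divide $[s_-,s_+]$ into intervals $J_0,\dots,J_n$. On each $J_j$ the isotopy class of the multicurve $Q\cap S_s\subset S$ is constant. This multicurve contains a curve $\gamma_j$ that cuts $\Sigma$; otherwise it could be isotoped off $\Sigma$, and $Q$ would miss a page. The multicurves for consecutive intervals can be made to agree outside at most three disks. In each disk, each multicurve consists of at most two arcs and some trivial circles. So $\gamma_j$ and $\gamma_{j+1}$ can be isotoped to meet at most $12$ times.

Call $J_j$ \emph{low} if its multicurve can be isotoped off a meridian of $V_-$, and \emph{high} if it can be isotoped off a meridian of $V_+$. Since $Q$ misses a point of each spine, $J_0$ is low and $J_n$ is high. Let $J_l$ be the first high interval, and $J_k$ the last low interval with $k\leq l$. For suitable meridians $\mu_\pm$ of $V_\pm$ we get a chain
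\[ \mu_-,\ \gamma_k,\ \dots,\ \gamma_l,\ \mu_+ \]
of curves that cut $\Sigma$, in which consecutive terms meet at most $12$ times. We will shorten the chain to at most $3g+8$ terms, contradicting \eqref{eq:far}. We may assume $l\geq k+2$. Choose $s'\leq s''$ with $s'\in J_{k+1}$ and $s''\in J_{l-1}$.

At a regular level $s\in[s',s'']$, any curve of $Q\cap S_s$ that is trivial in $Q$ is also trivial in $S_s$. For otherwise, take a counterexample that is innermost in $Q$. The disk it bounds in $Q$ can be surgered along trivial curves of $S_s$ so that it lies on one side of $S_s$. The curve is then a meridian, and the level is low or high, contrary to the choice of $k$ and $l$.

Consider those isotopy classes in $S$ of the curves $\gamma_j$, $k<j<l$, that occur at neither level $s'$ nor level $s''$. Choose one level curve on $Q$ for each class. These curves are disjoint and essential in $Q$. Suppose two of them, $\gamma$ and $\gamma'$, cobound an annulus in $Q$. If the annulus meets $S_{s'}\cup S_{s''}$ in a core curve, replace $\gamma'$ by the core curve of intersection nearest to $\gamma$, and shorten the annulus accordingly. The interior of the annulus now meets $S_{s'}\cup S_{s''}$ only in curves that are trivial in both surfaces. Replacing the outermost subdisks they bound by disks in the level surfaces gives a homotopy from $\gamma$ to $\gamma'$ in $S\times[s',s'']$. So $\gamma$ and $\gamma'$ are isotopic in $S$, contrary to our choices.

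The chosen curves are therefore pairwise non-parallel in $Q$, and there are at most $3g$ of them. A shortest subchain uses each of these classes at most once. It uses at most two curves from each of the levels $s'$ and $s''$, since curves at one level are disjoint. Together with $\mu_\pm,\gamma_k,\gamma_l$, this makes at most $3g+8$ terms.
\end{proof}

Next we describe surfaces that miss several pages. Let $\Sigma_j=\Sigma\times\{s_j\}$, with $s_1<s_2<s_3$, be straight pages. Let $M'$ be the closure of the complement of thin product neighborhoods of these pages. Then $M'$ is the union, along incompressible annuli, of $H_a$, $H_b$, $W_0$, $W_1$ and two products $\Sigma\times I$ that lie between consecutive pages. In particular $M'$ is irreducible.

\begin{lemma}\label{lem:normal}
\begin{enumerate}
\item[(a)] A closed orientable incompressible surface in $M'$ with no sphere components can be isotoped to meet the two products in horizontal copies of $\Sigma$, each $W_i$ in incompressible annuli, and $H_a$ and $H_b$ in components of negative Euler characteristic.
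\item[(b)] Let $R\subset M'$ be a closed connected surface that separates $M$, and that separates $k\geq1$ of the two pairs $(\Sigma_1,\Sigma_2)$, $(\Sigma_2,\Sigma_3)$. Then $\chi(R)\leq k(2-2g)$. If equality holds, $R$ is isotopic in $M'$ to a union of annuli in $W_0\cup W_1$ and $k$ horizontal copies of $\Sigma$, one between each separated pair.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Minimize the intersection with the gluing annuli. It then consists of core curves. Each piece of the surface is incompressible, no piece is a disk, and no piece is an annulus parallel into a gluing annulus. No piece is closed, since all the regions are handlebodies. The pieces in $W_i$ are therefore annuli. By \cite[Section 3]{Wa}, a piece in $\Sigma\times I$ is parallel to a subsurface of $(\Sigma\times\{1\})\cup(\bdd\Sigma\times I)$, so it is isotopic to a horizontal copy of $\Sigma$.

Suppose a piece in $H_a$ or $H_b$ is an annulus. By \eqref{eq:hom}, both its ends lie on the same gluing annulus, say the one with core $\lambda_i$. Together with part of that annulus it forms a torus. This torus is compressible in the handlebody and does not lie in a ball, so it bounds a solid torus. Since $\lambda_i$ is not a proper power in $\pi_1H$, it is a longitude of that solid torus. So the piece is parallel into the gluing annulus, a contradiction.

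(b) Compress $R$ maximally in $M'$, discarding spheres. This preserves the mod $2$ homology class and does not decrease $\chi$. It increases $\chi$ if $R$ is compressible and has genus at least $2$. Apply (a) to the result. There is an odd number of horizontal copies of $\Sigma$ between each separated pair, and both claims follow.
\end{proof}

Call a surface \emph{standard} if it consists of one horizontal copy of $\Sigma$ and one incompressible annulus in each $W_i$. Such an annulus is boundary parallel. It cuts $W_i$ into a collar and a solid torus that carries $\pi_1W_i$; we say that the latter \emph{contains the core}. The \emph{index set} of a standard surface is the set $K\subset\{0,1\}$ of those $i$ for which the core of $W_i$ lies on the lower side. Up to collars, the lower side is $H_a\cup\bigcup_{i\in K}W_i$ and the upper side is $H_b\cup\bigcup_{i\notin K}W_i$. Thus $P_i$ is the standard surface with index set $\{i\}$.

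\section{The type of a spanning pair}\label{sect:type}

Let $C=H_1(H;\F)/\langle\lambda_0\rangle$, a vector space of dimension $g-1$. By \eqref{eq:hom}, the map $\pi_1H\to C$ kills both $\lambda_0$ and $\lambda_1$. Put
\[ G=\langle w_0\mid w_0^2\rangle * C*\langle w_1\mid w_1^2\rangle. \]
An \emph{$i$-basis} of $C$ is the image $(c_2,\dots,c_g)$ of elements of $\pi_1H$ that form a free basis together with $\lambda_i$. Define a determinant on $C$ by
\[ \det(c_2,\dots,c_g)=\det(\lambda_0,c_2,\dots,c_g), \]
where the right side is computed using a basis of $H_1(H;\Z)$. Since $\lambda_1=8\lambda_0$ and $8\cdot5=1$ in $\F$, an $i$-basis has determinant $\delta_i$, where
\[ \delta_0=\pm1,\qquad\delta_1=\pm5. \]
These are distinct elements of $\F/\pm1$.

Let $\rho:G\to\{\pm1\}$ send each $w_i$ to $-1$ and $C$ to $1$. Define $f:G\to\F e_0\oplus\F e_1\oplus C$ by
\[ f(w_i)=e_i,\qquad f(c)=c\ \text{ for }c\in C,\qquad f(xy)=f(x)+\rho(x)f(y). \]
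These rules are consistent on each free factor, so $f$ is well defined. The image under $f$ of any generating set of $G$ spans the target, which has dimension $g+1$. So \emph{$G$ cannot be generated by $g$ elements}.

If $\nu$ is a homomorphism from a free group with basis $x_1,\dots,x_{g+1}$ onto $G$, put
\[ \det\nu=\pm\det\big(f\nu(x_1),\dots,f\nu(x_{g+1})\big)\in\F/\pm1. \]
Nielsen moves on the basis act by elementary column operations and changes of sign, so $\det\nu$ is independent of the basis. As $\nu$ is onto, conjugating $\nu$ amounts to a change of basis, and does not affect $\det\nu$ either.

\begin{lemma}\label{lem:alg}
Suppose $\nu$ is onto and sends some basis to $(w_i,c_2,\dots,c_g,x)$, where $(c_2,\dots,c_g)$ is an $i$-basis and $x\in G$ is arbitrary. Then $\det\nu=\delta_i$.
\end{lemma}

\begin{proof}
Write $G=L*\langle w\rangle$, with $L=\langle w_i\rangle*C$ and $w=w_{1-i}$. Nielsen moves allow us to multiply $x$ on either side by elements of $L$. Since $x\notin L$, we may thus assume that $x=w$ or $x=wuw$, where $u$ is a reduced word that begins and ends in $L$. In the first case $\det\nu=\delta_i$.

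In a free product, if a reduced word begins and ends in the same factor, then so does each of its non-trivial powers, by induction on length. So in the second case each non-trivial power $x^n=wu^nw$ is a reduced word of length at least $3$ that begins and ends with $w$. An alternating product of such powers and non-trivial elements of $L$ is already reduced, and is not $w$. This contradicts the assumption that $\nu$ is onto.
\end{proof}

For compact intervals $J\subset J'$, the inclusion of $M-(\Sigma\times J')$ in $M-(\Sigma\times J)$ is a homotopy equivalence. So all these spaces, including the complements of straight pages, have the same fundamental group $\Pi$. It is the fundamental group of the cycle of spaces $H_a,W_0,H_b,W_1$. Define $\phi_a:\Pi\to G$ as follows. On
\[ \pi_1N_a=\langle w_0\rangle*_{\lambda_0}\pi_1H_a*_{\lambda_1}\langle w_1\rangle \]
it is the evident surjection, and it kills $\pi_1H_b$ and a chosen stable letter. This is consistent because each $\lambda_i$ is sent to $1$. Define $\phi_b$ symmetrically. Say that a homomorphism to $G$ \emph{involves} $w_i$ if its composition with the retraction $G\to\langle w_i\rangle$ is non-trivial.

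Finitely many pages at distinct levels can be straightened simultaneously, by the inverse of a diffeomorphism $(x,s)\mapsto(h_s(x),s)$ in which $h_s$ is the identity for large $|s|$. The identity component of $\mathrm{Diff}(S)$ is contractible \cite{EE}. So any two such diffeomorphisms are isotopic through others that straighten the same pages, and what follows does not depend on the choice.

Let $Q$ be a Heegaard surface of genus $g+1$ in $M$. A \emph{spanning pair} for $Q$ is a pair of pages, one in the interior of each handlebody. They lie at different levels, because two pages at the same level always intersect. Let $X$ be the handlebody that contains the lower page, and $Y$ the one that contains the upper page. After straightening we obtain homomorphisms, defined up to conjugacy,
\begin{align*}
\nu_a&:\pi_1X\longrightarrow\pi_1(M-\text{upper page})\xrightarrow{\ \phi_a\ }G,\\
\nu_b&:\pi_1Y\longrightarrow\pi_1(M-\text{lower page})\xrightarrow{\ \phi_b\ }G.
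\end{align*}
Note that $\nu_a$ does not depend on the lower page, nor $\nu_b$ on the upper page.

\begin{defin}\label{def:type}
The \emph{type} of the spanning pair is the set of $i\in\{0,1\}$ for which at least one of the following holds:
\begin{enumerate}
\item $\nu_a$ is onto and $\det\nu_a=\delta_i$;
\item $\nu_b$ is onto and $\det\nu_b=\delta_{1-i}$;
\item neither map is onto, $\nu_a$ involves $w_i$, and $\nu_b$ involves $w_{1-i}$.
\end{enumerate}
\end{defin}

The type is unchanged by small isotopies of $Q$ and by small vertical motions of the pages. The definition is symmetric under exchanging $a$ with $b$, lower with upper, and $i$ with $1-i$ in the type.

\begin{lemma}\label{lem:compute}
Suppose the pages of a spanning pair are straight. Suppose $X$ has a non-separating meridian disk, disjoint from the pages, along which $Q$ compresses to a standard surface with index set $K$. Then $K\neq\{0,1\}$. If $K=\{i\}$, the type is $\{i\}$. If $K=\emptyset$, the type is determined by $\nu_b$.
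\end{lemma}

\begin{proof}
Let $X'$ and $Y'$ be the lower and upper sides of the standard surface. Then $X'$ is a genus $g$ handlebody, $X$ is $X'$ with a $1$-handle added, and $Y'$ is $Y$ with a $2$-handle added. Since $\pi_1N_a$ maps onto $G$, it cannot be generated by $g$ elements, so $K\neq\{0,1\}$. The surface $\bdd Y'$ lies between the pages and $\pi_1Y\to\pi_1Y'$ is onto. Hence, up to conjugacy, the image of $\nu_b$ is generated by $C$ and the $w_j$ with $j\notin K$.

If $K=\emptyset$, then $\nu_b$ is onto. The image of $\nu_a$ is generated by $C$ and one more element, so $\nu_a$ is not onto. Only condition (2) can hold.

If $K=\{i\}$, then $\nu_b$ involves $w_{1-i}$ but not $w_i$, so it is not onto. The map $\nu_a$ sends a basis to a tuple $(w_i,c_2,\dots,c_g,x)$ as in Lemma \ref{lem:alg}. If $\nu_a$ is onto, the type is $\{i\}$ by that lemma and (1). If not, the type is $\{i\}$ by (3).
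\end{proof}

\section{Changing the pages}\label{sect:change}

In the next two lemmas, $Q$ is a Heegaard surface of genus $g+1$ that is disjoint from straight pages $\Sigma_1,\Sigma_2,\Sigma_3$ at increasing levels. We may assume $Q\subset M'$.

\begin{lemma}\label{lem:same}
If $\Sigma_1$ lies in one handlebody $X$, and $\Sigma_2,\Sigma_3$ lie in the other handlebody $Y$, then $(\Sigma_1,\Sigma_2)$ and $(\Sigma_1,\Sigma_3)$ have the same type.
\end{lemma}

\begin{proof}
The two pairs have the same $\nu_b$. If $X$ can be isotoped in the complement of the pages to miss $\Sigma\times[s_2,s_3]$, they also have the same $\nu_a$, and we are done.

Suppose $Q$ is incompressible in $M'$, and position it as in Lemma \ref{lem:normal}(a). Since $\chi(Q)=-2g>3(2-2g)$, it contains at most two horizontal copies of $\Sigma$. An odd number of these lie between $\Sigma_1$ and $\Sigma_2$, and an even number between $\Sigma_2$ and $\Sigma_3$. So the even number is zero, and $X$ misses $\Sigma\times[s_2,s_3]$.

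Now suppose $Q$ has a compressing disk $D\subset M'$. We may assume $D$ is non-separating. Indeed, a separating $D$ cuts $X$ or $Y$ into two handlebodies of positive genus, whose genera sum to $g+1$. By Lemma \ref{lem:normal}(b), a piece that contains a page has genus at least $g$. So one piece is a solid torus containing no page, and we can use its meridian disk instead.

Compressing along $D$ gives a genus $g$ surface that separates $\Sigma_1$ from $\Sigma_2\cup\Sigma_3$. By Lemma \ref{lem:normal}(b), after an isotopy in $M'$ this surface is standard, and its lower side $X'$ misses $\Sigma\times[s_2,s_3]$. If $D\subset Y$, then $X\subset X'$ and we are done. If $D\subset X$, then Lemma \ref{lem:compute} applies to both pairs, with the same $K$ and the same $\nu_b$.
\end{proof}

By symmetry, the corresponding statement holds when $\Sigma_1$ and $\Sigma_2$ lie in one handlebody and $\Sigma_3$ in the other. The remaining arrangement is the one that distinguishes genus $2$.

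\begin{lemma}\label{lem:flip}
Suppose $\Sigma_2$ lies in one handlebody $U$, and $\Sigma_1,\Sigma_3$ lie in the other handlebody $O$. Then $g=2$, and for some $i$ the pairs $(\Sigma_1,\Sigma_2)$ and $(\Sigma_2,\Sigma_3)$ have types $\{i\}$ and $\{1-i\}$ respectively.
\end{lemma}

\begin{proof}
Lemma \ref{lem:normal}(b) gives $-2g\leq4-4g$. So $g=2$ and equality holds. We may then assume that $Q$ consists of two horizontal copies of $\Sigma$ and two annuli in each $W_j$. The two annuli cut $W_j$ into three solid tori. One contains the core, and in the other two $\lambda_j$ is a longitude. Both $H_a$ and $H_b$ lie in $O$.

Call $W_j$ \emph{crossed} if its annuli join one copy of $\Sigma$ to the other. In that case the middle solid torus lies in $O$ and joins $\Aaa_{ja}$ to $\Aaa_{jb}$. Otherwise each annulus has both ends on the same copy of $\Sigma$, and the middle solid torus lies in $U$.

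Since $Q$ is connected, some $W_j$ is crossed. If both were crossed, then, as $2$ is invertible in $\F$, we would have
\[ H_1(O;\F)\cong\F\oplus\frac{H_1(H_a;\F)\oplus H_1(H_b;\F)}{\langle(\lambda_0,-\lambda_0),\ (\lambda_1,-\lambda_1)\rangle}. \]
By \eqref{eq:hom} this has dimension $4$, which is impossible for a genus $3$ handlebody. So exactly one is crossed. The two cases differ only by an exchange of indices, so say it is $W_0$.

Now $O$ is a linear chain made of $H_a$, $H_b$ and three solid tori. So the homomorphisms defined on $\pi_1O$ involve $w_j$ exactly when the core of $W_j$ lies in $O$. The handlebody $U$ is a neighborhood of the twice-punctured torus $T$ from Proposition \ref{prop:product}, with the surgery on $\lambda_j$ performed exactly when the core of $W_j$ lies in $U$. So $\pi_1U$ has a basis $(u_0,u_1,t)$, in which $u_j$ is conjugate to $w_j$ if the core of $W_j$ lies in $U$, and to $\lambda_j$ if it does not. There are three cases.

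\emph{Both cores lie in $O$.} Then an incompressible annulus in $O$ cuts off a copy of $N_a$, or of the corresponding manifold $N_b$. This manifold is aspherical, has free fundamental group, and has Euler characteristic $-1$. So its fundamental group has rank $2$. But that group maps onto $G$, a contradiction.

\emph{The core of $W_i$ lies in $O$ and the core of $W_{1-i}$ lies in $U$.} The maps on $\pi_1O$ involve $w_i$ but not $w_{1-i}$. The maps on $\pi_1U$ involve $w_{1-i}$; they kill $u_i$, so they are not onto. By condition (3), the lower pair has type $\{i\}$ and the upper pair has type $\{1-i\}$.

\emph{Both cores lie in $U$.} The maps on $\pi_1O$ are not onto, and $U$ is the handlebody constructed in Proposition \ref{prop:product}. As shown there, $U$ is the boundary connected sum of $H_a\cup W_1$ and $W_0$, along an arc in $\Sigma$; the isotopy that exhibits this pushes down into $N_a$ and so misses $\Sigma_3$. Hence for the upper pair $\nu_a$ is onto, with determinant $\delta_1$ by Lemma \ref{lem:alg}. Likewise, using $H_b\cup W_1$, for the lower pair $\nu_b$ is onto with determinant $\delta_1$. So the lower pair has type $\{0\}$ and the upper pair has type $\{1\}$.
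\end{proof}

Suppose one handlebody of $Q$ is marked. The \emph{signed type} of a spanning pair is its type if the marked handlebody contains the lower page. Otherwise it is the image of the type under $i\mapsto1-i$.

\begin{prop}\label{prop:indep}
All spanning pairs for a given genus $g+1$ Heegaard surface have the same signed type. If $g\geq3$, they all have the same type.
\end{prop}

\begin{proof}
Given two spanning pairs, move the pages slightly so that all four levels are distinct. Pass from one pair to the other by replacing one page at a time. Each step concerns three pages, which we may straighten. Either Lemma \ref{lem:same} or its mirror image applies, and then both type and signed type are preserved. Or Lemma \ref{lem:flip} applies, and then $g=2$ and the signed type is preserved.
\end{proof}

\section{Two stabilizations are needed}\label{sect:end}

\begin{prop}\label{prop:isotopy}
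Let $Q$ and $Q'$ be genus $g+1$ Heegaard surfaces in $M$, each having a spanning pair. Suppose an isotopy carries $Q$ to $Q'$, and mark handlebodies that correspond under it. Then $Q$ and $Q'$ have the same signed type. If $g\geq3$, they have the same type.
\end{prop}

\begin{proof}
Choose a sweep-out $Q_t$, $-1<t<1$, with $Q_0=Q$, and carry it along the isotopy. This gives surfaces $Q_{r,t}$, $0\leq r\leq1$, with $Q_{0,0}=Q$ and $Q_{1,0}=Q'$. The two sides of $Q_{r,t}$ are a handlebody $X_{r,t}$ that grows with $t$ and a handlebody $Y_{r,t}$ that shrinks. Let $\mathcal U_X$ be the set of $(r,t)$ for which the interior of $X_{r,t}$ contains a page, and define $\mathcal U_Y$ similarly. Both sets are open.

By Sard's theorem, any smooth graph in $M$ meets some level $S_s$ in a finite set, and so misses some page. Apply this to the spines of the sweep-outs. By compactness there is $\tau<1$ so that $(r,-\tau)\in\mathcal U_Y$ and $(r,\tau)\in\mathcal U_X$ for all $r$.

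Restrict to the rectangle $[0,1]\times[-\tau,\tau]$, and perturb the family so that every surface is tame. A small enough perturbation keeps the surfaces nested in $t$. It also preserves the conditions on the top and bottom edges, and the types at $(0,0)$ and $(1,0)$. By Proposition \ref{prop:page}, $\mathcal U_X$ and $\mathcal U_Y$ now cover the rectangle.

On each vertical segment, $\mathcal U_X$ is a non-empty final interval and $\mathcal U_Y$ is a non-empty initial interval. They are open and cover the segment, so they overlap in a non-empty interval. The open set $\mathcal U_X\cap\mathcal U_Y$ therefore has non-empty connected vertical slices, and so is connected. By Proposition \ref{prop:indep}, the signed type is a well-defined function on this set, as is the type when $g\geq3$. These functions are locally constant, so they take the same values at $(0,0)$ and $(1,0)$.
\end{proof}

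Place $P_i$ as a standard surface between two straight pages, and stabilize it inside a small ball. Call the result $Q_i$. The two pages form a spanning pair for $Q_i$, and the lower page lies on the same side as $H_a$. By Lemma \ref{lem:compute}, this pair has type $\{i\}$.

\begin{thm}\label{thm:high}
For every $g\geq3$ there is a closed orientable hyperbolic $3$-manifold with a Dehn-derived pair of genus $g$ Heegaard splittings, each of Hempel distance $3$, that become isotopic after two stabilizations but not after one.
\end{thm}

\begin{proof}
Take $M$, $P_0$ and $P_1$ as above. The surfaces $Q_0$ and $Q_1$ have different types, so by Proposition \ref{prop:isotopy} they are not isotopic. The remaining claims are Propositions \ref{prop:upper} and \ref{prop:hyp}.
\end{proof}

\begin{thm}\label{thm:sides}
There is a closed hyperbolic $3$-manifold with a Dehn-derived pair of class $M_{\times I}$ for which every isotopy between the once-stabilized splittings carries the side containing $H_a$ to the side containing $H_b$.
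\end{thm}

\begin{proof}
Take $g=2$, and for each $Q_i$ mark the side containing $H_a$. The signed types are $\{0\}$ and $\{1\}$. By Proposition \ref{prop:isotopy}, no isotopy carries one marked side to the other.
\end{proof}

\noindent{\bf Remarks.} By Proposition \ref{prop:upper}, two is the largest number of stabilizations that a Dehn-derived pair can require, and Theorem \ref{thm:high} shows that this number is attained in every genus $g\geq3$. We have not determined the largest number that an arbitrary pair of genus $g\geq 3$ splittings can require. For even $g$ it is at least $g/2$ by \cite{Ta}.

\end{document}
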